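\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[A four-thirds law for surface groups]{A four-thirds law for surface groups in hyperbolic $4$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete oriented hyperbolic $4$-manifold which is homotopy equivalent to a closed oriented surface of genus $g$, and let $e$ be the self-intersection number of a generator of $H_2(M;\Z)$. We show that $e$ satisfies no inequality of Milnor--Wood type, that is, no bound linear in $g$. When the injectivity radius is bounded below, we determine the maximal order of growth of $|e|$: it is $g^{4/3}$. Without that assumption, we construct convex cocompact examples for which $|e|$ is asymptotic to $g^2/72$. The main step towards the upper bound is a weak $L^{3/2}$ estimate for the local area of a surface carrying the homotopy type of $M$.
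\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $\Gamma$ be a discrete group of orientation-preserving isometries of the real hyperbolic space $\HH^4$, isomorphic to the fundamental group of a closed oriented surface of genus $g\geq2$. We call $\Gamma$ a \emph{surface group of genus $g$}. The second homology of $\Gamma\backslash\HH^4$ is infinite cyclic, and we write $e(\Gamma)$ for the self-intersection number of a generator. In this paper, we prove that $|e(\Gamma)|$ can be quadratic in $g$, and that its maximal order of growth drops to exactly $g^{4/3}$ under a lower bound on the injectivity radius.

If $\Gamma\backslash\HH^4$ is a plane bundle over the surface, then $e(\Gamma)$ is its Euler number. Nontrivial hyperbolic plane bundles were found by Gromov--Lawson--Thurston \cite{GLT}, Kuiper \cite{Kui} and Kapovich \cite{Kap93}, and further ones by Luo \cite{Luo} and Anan'in--Chiovetto \cite{AC}. Gromov, Lawson and Thurston conjectured that plane bundles satisfy $|e(\Gamma)|\leq 2g-2$, in analogy with the Milnor--Wood inequality.

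A surface group need not give a plane bundle: the constructions of \cite{GLT,Kui} also produce groups whose limit set is a wild knot. For arbitrary surface groups one has the following finiteness theorem (see also Belegradek \cite{Bel} for related results).

\begin{fact}[Kapovich \cite{Kap}]\label{fact:Kapovich}
For every $g\geq 2$, the supremum $E(g)$ of $|e(\Gamma)|$ over all surface groups $\Gamma$ of genus at most $g$ is finite.
\end{fact}

The bound in \cite{Kap} is exponential in the genus, whereas $|e(\Gamma)|$ is at most linear in the genus in all the earlier examples known to us. This leaves the following problem.

\begin{problem}\label{problem:main}
How large can $|e(\Gamma)|$ be in terms of the genus? In particular, does the inequality of Gromov--Lawson--Thurston hold for all surface groups after multiplying its right-hand side by a universal constant?
\end{problem}

We answer the second question in the negative, and we answer the first, up to multiplicative constants, for manifolds of bounded geometry.

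\subsection{Surface groups with injectivity radius bounded below}

We say that $\Gamma$ is \emph{$\varepsilon$-thick} if every nontrivial element moves every point by at least $\varepsilon$. Let $E_\varepsilon(g)$ be the supremum of $|e(\Gamma)|$ over the $\varepsilon$-thick surface groups of genus at most $g$.

\begin{theorem}[see also Theorems \ref{thm:upper} and \ref{thm:thickexample}]\label{thm:main}
For $0<\varepsilon\leq 1/2$ there is a constant $C=C(\varepsilon)$ such that
\[
C^{-1}g^{4/3}\leq E_\varepsilon(g)\leq C g^{4/3}
\]
for all sufficiently large $g$. The lower bound is attained by convex cocompact groups.
\end{theorem}

The upper bound holds for every $\varepsilon>0$, and so applies to all surface subgroups of a given torsion-free cocompact lattice. It has a counterpart for the complex hyperbolic plane, with exponent $3/2$ (Theorem \ref{thm:upper}).

Let us explain the exponent. By a theorem of Deroin--Tholozan, there is a $1$-Lipschitz homotopy equivalence from a closed hyperbolic surface to $\Gamma\backslash\HH^4$. Suppose that area $m$ is sent into one unit ball. The isoperimetric inequality makes the area in the concentric ball of radius $R$ grow like $me^R$, for as long as this area is large compared with the number of generators needed for the fundamental group of the ball. That number is $O(e^{3R})$. Hence the total area, which is of order $g$, is at least of order $m^{3/2}$. The unit ball therefore contributes $O(m^2)=O(g^{4/3})$ to the self-intersection number. Running the argument for many balls at once gives the same bound for the sum of all contributions.

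For the lower bound we use necklaces of round balls, with faces paired by half-turns. This construction, and the relation between $e(\Gamma)$ and the self-linking number of the necklace, are due to \cite{GLT,Kui}. We give a right-angled version which applies to every polygon in the cubic lattice. We then use polygons of length $\ell$ with self-linking number of order $\ell^{4/3}$. Such curves are known in the theory of thick knots, from the work of Cantarella--Kusner--Sullivan \cite{CKS}, Buck \cite{Buck} and Diao--Ernst--Janse van Rensburg \cite{DEJ}.

\subsection{Surface groups with a short geodesic}

The thickness assumption cannot be removed from Theorem \ref{thm:main}.

\begin{theorem}\label{thm:quadratic}
For every $n\geq1$ there is a convex cocompact surface group $\Gamma$ of genus $24n+21$ with
\[
|e(\Gamma)|=8n^2+O(n).
\]
In particular, $\liminf_{g\to\infty}E(g)/g^2\geq 1/72$.
\end{theorem}

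Here the necklace is invariant under a loxodromic element $\gamma$ with very small translation length and rotation angle. The quotient of the domain of discontinuity of $\gamma$ then contains a region close to the product of a square torus and a long interval. In such a product, the self-linking number of a curve can be quadratic in its length.

We do not claim that any of our examples are plane bundles, and our results do not decide the conjecture of \cite{GLT}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes terminology and collects some facts on linking numbers. The upper bound is proved in Section \ref{sec:upper}. In Section \ref{sec:necklace} we attach a surface group to a necklace and estimate its self-intersection number. Section \ref{sec:examples} gives the two families of examples, which complete the proofs of Theorems \ref{thm:main} and \ref{thm:quadratic}.

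\section{Preliminaries}\label{sec:prelim}

\subsection{Terminology}

We use the model $\HH^4=\R^3\times(0,\infty)$. A \emph{reflection} is a reflection in a plane or an inversion in a sphere of $\R^3$, extended to an isometry of $\HH^4$. The plane or sphere is its \emph{mirror}. A reflection whose mirror is orthogonal to the boundary of a ball preserves that ball.

The complex hyperbolic plane $\HH^2_\C$ is normalized to have sectional curvature in $[-4,-1]$. Surface groups, the number $e(\Gamma)$ and thickness are defined for $\HH^2_\C$ as for $\HH^4$. The following is a special case of \cite[Theorem 1]{DT}.

\begin{fact}[Deroin--Tholozan]\label{fact:DT}
Let $M$ be a complete Riemannian manifold of sectional curvature at most $-1$, whose fundamental group is that of a closed oriented surface of genus $g\geq2$. Then there are a closed hyperbolic surface $\Sigma$ of genus $g$ and a $1$-Lipschitz homotopy equivalence $f\colon\Sigma\to M$.
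\end{fact}

\subsection{Preliminaries on linking numbers}\label{sec:linking}

Let $K,K'$ be disjoint null-homologous $1$-cycles in an oriented $3$-manifold $Y$. Their linking number is $\lk(K,K')=A\cdot K'$, where $A$ is any $2$-chain with $\partial A=K$. It is symmetric and bilinear. If $Y$ is the boundary of an oriented $4$-manifold with $H_2=0$, then $\lk(K,K')$ equals, up to a fixed sign, the intersection number of any two $2$-chains of the $4$-manifold bounded by $K$ and $K'$.

Let $Y$ be $\R^3$ or
\[
T:=\R^3/(2\Z\times2\Z\times\{0\}),
\]
with its decomposition into unit cubes. A \emph{cubical cycle} is a $1$-cycle made of edges of this decomposition. Fix $v=\frac1{100}(1,1,1)$. The $1$-skeleton is disjoint from its translate by $v$, so for a null-homologous cubical cycle $L$ we may put
\[
\lambda(L):=\lk(L,L+v).
\]

\begin{lemma}\label{lem:moves}
Let $L,L'$ be null-homologous cubical cycles in which every edge has coefficient $0$ or $\pm1$. If $L-L'$ is the boundary of a sum of $m$ oriented unit squares, then $|\lambda(L)-\lambda(L')|\leq2m$.
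\end{lemma}

\begin{proof}
Let $A$ be that sum. Then $\lambda(L)-\lambda(L')=A\cdot(L+v)+(A+v)\cdot L'$. A unit square of either of the two grids meets exactly one edge of the other, in one point.
\end{proof}

\section{An upper bound for thick surface groups}\label{sec:upper}

Let $X$ be $\HH^4$ or $\HH^2_\C$, and put $h=3$ or $h=4$ respectively. A ball of radius $R$ in $X$ has volume at most a constant times $e^{hR}$. In this section we prove the following theorem, which contains the upper bound of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:upper}
For every $\varepsilon>0$ there is a constant $C$ such that every $\varepsilon$-thick surface group $\Gamma$ of genus $g$ acting on $X$ satisfies
\[
|e(\Gamma)|\leq C g^{2-2/h}.
\]
\end{theorem}

Throughout the section, $C$ denotes constants depending only on $\varepsilon$. Put $M=\Gamma\backslash X$ and take $f\colon\Sigma\to M$ as in Fact \ref{fact:DT}. Let $\mu$ be the push-forward under $f$ of the area measure of $\Sigma$. Its total mass is $4\pi(g-1)$.

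Put $r=\min(1,\varepsilon)/10$, and fix a maximal subset $\mathcal N\subset M$ whose points are at mutual distance at least $r$. The open balls $B(x,r)$, $x\in\mathcal N$, cover $M$.

\subsection{Lemmas for the proof of Theorem \ref{thm:upper}}

The first lemma is the usual nerve argument bounding rank by volume.

\begin{lemma}\label{lem:net}
\begin{enumerate}
\item A ball of radius $R$ in $M$ contains at most $Ce^{hR}$ points of $\mathcal N$.
\item Let $U$ be a union of $N$ of the balls $B(x,r)$, $x\in\mathcal N$. The fundamental groups of the components of $U$ have generating sets of total cardinality at most $CN$.
\end{enumerate}
\end{lemma}

\begin{proof}
The balls $B(x,r/2)$, $x\in\mathcal N$, are disjoint and isometric to balls of $X$, so (1) follows by comparing volumes. Since $4r<\varepsilon$, each nonempty intersection of balls $B(x,r)$ lifts to an intersection of balls of $X$, and is thus contractible. Hence $U$ is homotopy equivalent to the nerve of its cover by the $N$ balls. By (1), this nerve has at most $CN$ edges.
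\end{proof}

Next we recall the linear isoperimetric inequality. We write $\Per$ for perimeter, and refer to \cite{Maggi} for the divergence theorem and the coarea formula for sets of finite perimeter.

\begin{lemma}\label{lem:iso}
Let $\Sigma_G$ be the cover of $\Sigma$ given by a subgroup $G\subset\pi_1(\Sigma)$ with $N$ generators. Every bounded set $\Omega\subset\Sigma_G$ of finite perimeter satisfies
\[
\Area(\Omega)\leq\Per(\Omega)+2\pi N.
\]
\end{lemma}

\begin{proof}
Suppose that $G$ is nontrivial. The convex core of $\Sigma_G$ has area $2\pi|\chi(\Sigma_G)|\leq2\pi N$. Its complement is a possibly empty union of funnels with metric $dt^2+\cosh^2t\,ds^2$, where $t$ is the distance to the core. The vector field $\tanh(t)\nabla t$, extended by zero on the core, is Lipschitz. It has norm at most $1$, and divergence $1$ on the funnels. By the divergence theorem, the part of $\Omega$ outside the core has area at most $\Per(\Omega)$.

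If $G$ is trivial, use the field $\tanh(t/2)\nabla t$, where $t$ is the distance to a point. It also has norm at most $1$ and divergence $1$.
\end{proof}

The following is the main estimate.

\begin{lemma}\label{lem:mass}
For any $n\geq1$ points $x_1,\dots,x_n\in M$,
\[
\mu\Bigl(\bigcup_{i=1}^nB(x_i,1)\Bigr)\leq C g^{1-1/h}n^{1/h}.
\]
\end{lemma}

\begin{proof}
If $n\geq g$, this follows from $\mu(M)\leq4\pi g$. Assume $n\leq g$. Define a $1$-Lipschitz function on $\Sigma$ by $u(y)=\min_id(f(y),x_i)$, and put
\[
\Omega_R=\{u<R\},\qquad a(R)=\Area(\Omega_R).
\]
We must bound $a(1)$. By the coarea formula,
\[
\int_{R_1}^{R_2}\Per(\Omega_R)\,dR\leq a(R_2)-a(R_1)\qquad(R_1<R_2).
\]
Hence $\Per(\Omega_R)\leq a'(R)<\infty$ for almost every $R$. Fix such an $R\geq1$.

Let $U$ be the union of those balls $B(x,r)$, $x\in\mathcal N$, which meet one of the closed balls $\overline{B}(x_i,R)$. Let $U_j$ be the components of $U$, and let $G_j$ be the image of $\pi_1(U_j)$ in $\pi_1(M)=\pi_1(\Sigma)$, defined up to conjugacy. By Lemma \ref{lem:net}, $G_j$ has $N_j$ generators, where $\sum_jN_j\leq Cne^{hR}$.

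The inclusion of $U_j$ lifts to the cover of $M$ given by $G_j$. Since $f$ induces an isomorphism of fundamental groups, the pull-back of this cover by $f$ is $\Sigma_{G_j}$. Therefore the whole open set $f^{-1}(U_j)$, whether or not it is connected, lifts injectively to $\Sigma_{G_j}$. We may thus apply Lemma \ref{lem:iso} to each set $\Omega_R\cap f^{-1}(U_j)$. The disjoint open sets $f^{-1}(U_j)$ cover the closure of $\Omega_R$, so both areas and perimeters add up. We obtain
\begin{equation}\label{eq:ode}
a(R)\leq a'(R)+Cne^{hR}\qquad\text{for almost every }R\geq1.
\end{equation}

Since $a$ is nondecreasing, \eqref{eq:ode} gives, for every $R\geq1$,
\[
e^{-R}a(R)-e^{-1}a(1)\geq\int_1^Re^{-s}\bigl(a'(s)-a(s)\bigr)\,ds\geq-Cne^{(h-1)R}.
\]
As $a(R)\leq4\pi g$, it follows that $a(1)\leq C(ge^{-R}+ne^{(h-1)R})$. Now take $R=1+\frac1h\log(g/n)$.
\end{proof}

\begin{lemma}\label{lem:thom}
We have $|e(\Gamma)|\leq C\sum_{x\in\mathcal N}\mu(B(x,1))^2$.
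\end{lemma}

\begin{proof}
The metric and the Levi-Civita connection determine a Thom form of the oriented bundle $TM$ \cite{MQ}, which after a radial reparametrization of the fibers is supported in the disc bundle of radius $r$. The map $(y,\xi)\mapsto(y,\exp_y\xi)$ carries it to a closed $4$-form $\Theta$ on $M\times M$, Poincar\'e dual to the diagonal and supported in $\{(y,z)\mid d(y,z)\leq r\}$. The construction commutes with orientation-preserving local isometries and $X$ is homogeneous, so $|\Theta|\leq C$. Since $f$ is $1$-Lipschitz,
\[
|e(\Gamma)|=\Bigl|\int_{\Sigma\times\Sigma}(f\times f)^*\Theta\Bigr|\leq C\,(\mu\times\mu)\{(y,z)\mid d(y,z)\leq r\}.
\]
Any two points at distance at most $r$ lie in a common ball $B(x,1)$ with $x\in\mathcal N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

List the nonzero numbers $\mu(B(x,1))$, $x\in\mathcal N$, as $m_1\geq m_2\geq\cdots$. By Lemma \ref{lem:net}~(1), each point of $M$ lies in at most $C$ of these balls. Lemma \ref{lem:mass}, applied to the centers of the first $n$ balls, gives
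\[
nm_n\leq m_1+\dots+m_n\leq Cg^{1-1/h}n^{1/h}.
\]
Thus $m_n\leq C(g/n)^{1-1/h}$. By Lemma \ref{lem:thom},
\[
|e(\Gamma)|\leq Cg^{2-2/h}\sum_{n\geq1}n^{-2+2/h},
\]
and the series converges because $h>2$. \qed

\section{Surface groups associated with necklaces}\label{sec:necklace}

In this section we adapt the construction of \cite{GLT,Kui} to right-angled necklaces, which may be periodic.

\subsection{Necklaces and their core polygons}

\begin{definition}\label{def:necklace}
A \emph{necklace} is a family of closed round balls $B_i\subset\R^3$ and reflections $S_i$ $(i\in I)$, together with a group $D$, of one of the following two types.
\begin{itemize}
\item \emph{Closed type.} $I=\Z/\nu\Z$ with $\nu\geq6$ even, and $D$ is trivial.
\item \emph{Periodic type.} $I$ consists of two copies of $\Z$, and no $B_i$ contains $0$. The group $D$ is generated by an orientation-preserving similarity $\gamma$ which fixes $0$ and is not an isometry. It shifts the two copies of $\Z$ by positive even integers $\nu_1,\nu_2$, in such a way that $\gamma B_i=B_{\gamma i}$ and $\gamma S_i\gamma^{-1}=S_{\gamma i}$. We put $\nu=\nu_1+\nu_2$.
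\end{itemize}
In both cases we require:
\begin{enumerate}
\item[(N1)] Consecutive balls have orthogonal boundaries, and any other two distinct balls are disjoint.
\item[(N2)] $S_i$ preserves each of $B_{i-1},B_i,B_{i+1}$ and commutes with $S_{i+1}$.
\end{enumerate}
\end{definition}

Let $H_i\subset\HH^4$ be the hemisphere over $B_i$, and let $U_i$ be the open half-space below it. Put
\[
Q=\HH^4\smallsetminus\bigcup_iU_i,\qquad F_i=Q\cap H_i,\qquad E_i=H_i\cap H_{i+1}.
\]
Then $Q$ is a convex right-angled polyhedron with faces $F_i$, and $F_i$ is bounded by the two disjoint planes $E_{i-1}$ and $E_i$. Let $d_0$ be the infimum of the distances between distinct nonconsecutive hyperplanes $H_i$. It is positive. In the periodic case this is because $I/D$ is finite and $\gamma^kB_j$ tends to $0$ or $\infty$ as $k\to\pm\infty$.

A \emph{core polygon} is obtained by choosing points $p_i\in E_i$ in a $D$-equivariant way and taking the geodesic segments $[p_{i-1},p_i]\subset F_i$. In the periodic case we reverse the orientation of the second component.

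Let $\overline Q$ be the closure of $Q$ in $\HH^4\cup\partial\HH^4$, with the points $0,\infty$ removed in the periodic case. Then $\overline Q/D$ is a compact topological $4$-manifold with $H_2=0$. Vertical projection identifies its boundary with $\R^3\cup\{\infty\}$ or with $(\R^3\smallsetminus\{0\})/D\cong S^2\times S^1$. A core polygon defines a null-homologous cycle in this boundary, and we compute linking numbers there.

\begin{proposition}\label{prop:necklace}
Every necklace gives a convex cocompact surface group $\Gamma$ with the following properties.
\begin{enumerate}
\item Its genus is $\nu/2-1$ in the closed case and $\nu/2+1$ in the periodic case.
\item In the closed case, $\Gamma$ is $d_0/2$-thick.
\item Any two disjoint core polygons $K,K'$ satisfy
\[
\bigl|\,|e(\Gamma)|-4|\lk(K,K')|\,\bigr|\leq200\nu.
\]
\end{enumerate}
\end{proposition}

\subsection{Construction of the group}

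Let $R_i$ be the reflection in $H_i$, and put $\tau_i=R_iS_i$. By (N1) and (N2), $\tau_i$ is an orientation-preserving involution which commutes with $\tau_{i\pm1}$. It exchanges the two sides of $H_i$ and preserves $U_{i-1}$ and $U_{i+1}$. In particular, it preserves $F_i$. Let
\[
W=\langle s_i\ (i\in I)\mid s_i^2=(s_is_{i+1})^2=1\rangle
\]
act on $\HH^4$ through $s_i\mapsto\tau_i$. This extends to an action of $W\rtimes D$. For $J\subset I$, let $W_J$ be the subgroup generated by the $s_i$ with $i\in J$.

The next lemma is a case of Poincar\'e's polyhedron theorem. We include the argument because we need its last assertion.

\begin{lemma}\label{lem:tiling}
The polyhedra $wQ$ $(w\in W)$ cover $\HH^4$ and have disjoint interiors. For $x\in Q$, the set $J=\{i\mid d(x,H_i)<d_0/2\}$ is empty, a singleton or a consecutive pair, and $B(x,d_0/2)$ is covered by the polyhedra $wQ$ with $w\in W_J$.
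\end{lemma}

\begin{proof}
The description of $J$ follows from the definition of $d_0$. Let $w\in W_J$ and $j\notin J$. We claim that $B(wx,d_0/2)$ misses $\overline{U_j}$. If $j$ is consecutive to every element of $J$, this holds because $w$ preserves $U_j$. Otherwise some $i\in J$ satisfies $d(H_i,U_j)\geq d_0$, while $d(wx,H_i)=d(x,H_i)<d_0/2$. This proves the claim. Consequently, the polyhedra $wQ$ $(w\in W_J)$ meet $B(x,d_0/2)$ exactly in the pieces into which the hyperplanes $H_i$ $(i\in J)$ cut this ball.

Form the quotient of $W\times Q$ by the identifications $(w,x)\sim(ws_i,\tau_ix)$ for $x\in F_i$. By the preceding paragraph, it is a connected hyperbolic manifold in which every point is the center of an embedded ball of radius $d_0/2$. It is therefore complete. The local isometry $(w,x)\mapsto wx$ to $\HH^4$ is then a covering, and hence a bijection.
\end{proof}

It follows that $W\rtimes D$ acts faithfully and properly discontinuously. Define a homomorphism $W\rtimes D\to(\Z/2\Z)^2$ by sending $D$ to $0$, and $s_i$ to $(1,0)$ or $(0,1)$ according to the parity of $i$. Let $\Gamma$ be its kernel.

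\begin{proof}[Proof of Proposition \ref{prop:necklace}, except for {\rm(3)}]
The group $\Gamma$ is normal and meets each group $W_J$ of Lemma \ref{lem:tiling} trivially. Since $D$ acts freely, that lemma shows that $\Gamma$ acts freely, and that (2) holds.

An ideal point $\xi$ of $\overline Q$ lies on the spheres $\partial B_i$ for $i$ in a set $J$ of at most two consecutive indices. As in the proof of Lemma \ref{lem:tiling}, the points of $W_J\xi$ lie in no other ball, and a neighborhood of $\xi$ is covered by the sets $w\overline Q$ with $w\in W_J$. As $D$ acts properly on $\overline Q$, the point $\xi$ is not a limit point. The convex hull of the limit set therefore meets $Q$ in a closed subset of $\overline Q$, which is compact modulo $D$. Thus $\Gamma$ is convex cocompact.

Let $P$ be a $\nu$-gon in the closed case. In the periodic case, let $P$ be an infinite strip whose boundary is divided into edges indexed by $I$, with $D$ acting by translation. Gluing $W\times P$ by $(w,y)\sim(ws_i,y)$ for $y$ in the $i$-th edge gives a plane $\mathcal P$. It is the usual tiling of $\HH^2$ by reflections in the sides of a right-angled polygon. The quotient $\Sigma=\Gamma\backslash\mathcal P$ is a closed surface with fundamental group $\Gamma$. It is orientable, since the parity character $\sgn$ of $W$, extended trivially to $D$, is trivial on $\Gamma$. It is made of four copies of $P/D$, with $2\nu$ edges and $\nu$ vertices. Hence $\chi(\Sigma)=4\chi(P/D)-\nu$, which gives (1).
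\end{proof}

\subsection{The self-intersection number}

We shall use the following observation. If two geodesic triangles in $\HH^4$ each miss the boundary of the other, then they meet in at most one point, and their intersection number is $0$ or $\pm1$. This number does not change under small motions of the vertices.

\begin{proof}[Proof of Proposition \ref{prop:necklace}~{\rm(3)}]
\emph{Step 1: a cycle representing the generator.}
The commuting involutions $S_i,S_{i+1}$ preserve the plane $E_i$, so they have a common fixed point $p_i\in E_i$. Choose these points $D$-equivariantly, and let $K_0$ be the resulting core polygon. Its edge $[p_{i-1},p_i]$ is fixed pointwise by $\tau_i$. Hence a $D$-equivariant map $P\to Q$ with boundary $K_0$ extends to an equivariant map $\mathcal P\to\HH^4$, which induces a homotopy equivalence $\Sigma\to\Gamma\backslash\HH^4$. Since $H_2(Q/D)=0$, for any $2$-chain $A$ in $Q/D$ with boundary $K_0$ the cycle
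\[
Z(A)=\sum_{w\in(\Z/2\Z)^2}\sgn(w)\,wA
\]
represents a generator of $H_2(\Gamma\backslash\HH^4)$, independently of $A$.

We take $A$ to be a sum of geodesic triangles, as follows. Choose points $q_i$ in the interior of $Q$, equivariantly. Take the triangles $[p_{i-1},p_i,q_i]$ and $[p_{i-1},q_i,q_{i-1}]$, and fill the polygon $(q_i)$, modulo $D$, with geodesic triangles in the interior of $Q$. We regard $A$ as a $D$-invariant chain in $Q$. Each $p_i$ is a vertex of three of its triangles. A triangle meets $\partial Q$ only in the face spanned by its vertices of the form $p_i$.

Construct a second chain $A'$ in the same way, with its interior vertices in general position with respect to $A$. Then a triangle of $A$ and a triangle of $A'$ with no common vertex each miss the boundary of the other. Let $\sigma$ be the sum of the intersection numbers of these pairs, counted modulo $D$.

\emph{Step 2: comparison of $\sigma$ with $e(\Gamma)$.}
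Lift $Z(A)$ and $Z(A')$ to $\HH^4$. Move the vertices of the second cycle slightly, $\Gamma$-equivariantly and into general position. Then $e(\Gamma)$ is the sum of the intersection numbers of the pairs of triangles $(w\Delta,w'\Delta')$, counted modulo $\Gamma$. We sort the pairs according to their position before the motion.

The vertices $wp_i$ form $\nu$ orbits under $\Gamma$, and each belongs to $12$ triangles of either cycle. So the pairs with a common vertex contribute at most $144\nu$ in absolute value.

A pair with no common vertex and with $w\neq w'$ is disjoint. Indeed, the two triangles could meet only in $wK_0\cap w'K_0$, and the polygons $wK_0$ meet only in common edges and vertices.

A pair with no common vertex and with $w=w'$ contributes $\sgn(w)^2\,\Delta\cdot\Delta'=\Delta\cdot\Delta'$, because $w$ preserves the orientation of $\HH^4$. There are four $\Gamma$-orbits of polyhedra $wQ$, so
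\begin{equation}\label{eq:step2}
|e(\Gamma)-4\sigma|\leq144\nu.
\end{equation}

\emph{Step 3: comparison of $\sigma$ with a linking number.}
Now move the vertices $p_i$ of $A'$ slightly inside $E_i$, and put the resulting chain in general position with respect to $A$. Its boundary is a core polygon $K_0'$ disjoint from $K_0$, and its intersection number with $A$ in $\overline Q/D$ is $\pm\lk(K_0,K_0')$. Modulo $D$, at most $9\nu$ pairs of triangles had a common vertex. Hence
\begin{equation}\label{eq:step3}
\bigl|\,|\sigma|-|\lk(K_0,K_0')|\,\bigr|\leq9\nu.
\end{equation}

Finally, we pass from $(K_0,K_0')$ to $(K,K')$ by moving the $2\nu$ vertices, modulo $D$, one at a time along geodesics in the planes $E_i$. We may assume general position, since small perturbations do not change linking numbers. Moving a vertex in $E_i$ sweeps out one geodesic triangle in $F_i$ and one in $F_{i+1}$. The other polygon has just one edge in each of these faces, so the linking number changes by at most $2$. Thus $|\lk(K,K')-\lk(K_0,K_0')|\leq4\nu$. Together with \eqref{eq:step2} and \eqref{eq:step3}, this gives (3), as $144+36+16<200$.
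\end{proof}

\section{Examples}\label{sec:examples}

In this section, the constants implied by $O(\cdot)$ are universal.

\subsection{Necklaces along lattice paths}\label{sec:lattice}

Let $L$ be a disjoint union of embedded closed or bi-infinite edge paths in the unit cubic grid of $\R^3$. Place a ball of radius $2/5$ at each vertex of $L$, and a ball of radius $3/10$ at the midpoint of each edge of $L$. Consecutive balls are orthogonal, since
\[
(2/5)^2+(3/10)^2=(1/2)^2.
\]
For nonconsecutive balls, the distance $c$ between the centers is at least $1$ for two vertices, $1/\sqrt2$ for two midpoints, and $\sqrt5/2$ for a vertex and a midpoint. So these balls are disjoint. If their radii are $\rho$ and $\rho'$, the distance $d$ between the corresponding hyperplanes satisfies
\begin{equation}\label{eq:d0}
\cosh d=\frac{c^2-\rho^2-\rho'^2}{2\rho\rho'}\geq\frac{16}9>\cosh1.
\end{equation}

Any three consecutive centers lie in a plane parallel to a coordinate plane. Let $S_i$ be the reflection in such a plane through the centers of $B_{i-1},B_i,B_{i+1}$. Two consecutive mirrors are equal or orthogonal. Thus (N1) and (N2) hold.

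The plane $E_i$ projects to an open disc of radius $6/25$, perpendicular to an edge of $L$ and centered on it at distance $8/25$ from a vertex. The points where $L$ and $L+v$ cross these discs define two core polygons $K$ and $K'$. Their projections are obtained from $L$ and $L+v$ by cutting off the corners. Near a corner the two curves lie in distinct parallel planes, so the cuts create no crossings. Hence, whenever $L$ defines a null-homologous cycle in $\R^3$ or in $T$,
\begin{equation}\label{eq:lambda}
\lk(K,K')=\lambda(L).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

In view of Theorem \ref{thm:upper}, it remains to prove the following. The lower bound for a given $g$ then follows by taking the largest $n$ with $C_1n^3\leq g$.

\begin{theorem}\label{thm:thickexample}
There is a constant $C_1$ such that, for every $n\geq1$, some $1/2$-thick convex cocompact surface group $\Gamma$ of genus at most $C_1n^3$ satisfies $|e(\Gamma)|=8n^4+O(n^3)$.
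\end{theorem}

\begin{proof}
We start from two linked bundles of $n^2$ loops each, as in the examples of \cite{Buck,CKS}. For $1\leq i,j\leq n$, let $\alpha_{ij}$ and $\beta_{ij}$ be the boundaries of the rectangles
\[
[-n-i,n+i]^2\times\{j\}\quad\text{and}\quad[n+1-i,2n+i]\times\{j\}\times[1-i,n+i],
\]
with parallel orientations within each family. These $2n^2$ lattice polygons are disjoint and have total length $O(n^3)$. Every $\alpha_{ij}$ crosses every rectangle of the second family exactly once, always in the same direction. A rectangle is disjoint from the $v$-translates of all the curves in its own family. Hence the sum $L'$ of all the curves has $|\lambda(L')|=2n^4$, and so does its dilation by any positive integer.

Order the curves by running through the array $(\alpha_{ij})$ in a snake pattern ending at $\alpha_{11}$, and then through $(\beta_{ij})$ in a snake pattern starting at $\beta_{11}$. Successive curves can be joined by unit edges of the grid, and these $2n^2-1$ edges can be chosen pairwise disjoint. For $\alpha_{11}$ and $\beta_{11}$ we use the edge from $(n+1,1,1)$ to $(n,1,1)$. Perform an oriented band sum in the $1/4$-neighborhood of each joining edge. The result is a single embedded closed curve.

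Only finitely many local configurations occur in these band sums, up to translation. So after dilation by a sufficiently large integer independent of $n$, they can all be carried out in the cubic grid, each by adding the boundary of a bounded number of unit squares. We obtain an embedded lattice polygon $L$ of length $O(n^3)$, and Lemma \ref{lem:moves} gives $|\lambda(L)|=2n^4+O(n^2)$.

The necklace along $L$ is of closed type, with $\nu=O(n^3)$, and $d_0>1$ by \eqref{eq:d0}. Now apply Proposition \ref{prop:necklace} and \eqref{eq:lambda}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quadratic}}

We first find a suitable cycle in $T$. We describe lattice paths by words in the unit steps $\mathsf X,\mathsf Y,\mathsf Z$ along the three coordinate axes, and call the third coordinate the height. For $n\geq0$, consider the path starting at the origin given by
\begin{equation}\label{eq:word}
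(\mathsf X\mathsf Z)^{2n}(\mathsf Y\mathsf Z)^{2n}(\mathsf X^{-1}\mathsf Z)^{2n}(\mathsf Y^{-1}\mathsf Z)^{2n}\cdot
\mathsf X\mathsf Z\mathsf Y\,\mathsf Z^{-8n-2}\,\mathsf Y^{-1}\mathsf Z^{-1}\mathsf X\mathsf Z^2 .
\end{equation}
It has length $24n+10$ and ends at $(2,0,0)$, so it projects to a closed curve $\ell_n$ in $T$. Note that every horizontal step is preceded and followed by vertical steps, when the word is read cyclically.

The curve $\ell_n$ is embedded, as one sees by listing its vertices modulo $2$. At each height $0,\dots,8n$ there are two adjacent vertices, each with an even horizontal coordinate, and the vertex $(1,1)$ of the descending strand. At height $8n+1$ there are $(1,0)$ and $(1,1)$. At height $-1$ there are $(1,1)$, $(1,0)$ and $(0,0)$, and at height $-2$ there are $(1,0)$ and $(0,0)$.

Let $\ell_0'$ be the translate of $\ell_0$ by $(0,0,-4)$. It is disjoint from $\ell_n$ and homologous to it. Thus $L_n:=\ell_n-\ell_0'$ is a null-homologous cubical cycle of length $24n+20$.

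\begin{lemma}\label{lem:quadraticlink}
We have $|\lambda(L_n)|=2n^2+O(n)$.
\end{lemma}

\begin{proof}
For $0\leq j<4n$, let $c_j$ be the horizontal circle of length $2$ through $(0,0,2j)$, with direction $\mathsf X$, $\mathsf Y$, $\mathsf X^{-1}$ or $\mathsf Y^{-1}$ according as $\lfloor j/n\rfloor$ is $0$, $1$, $2$ or $3$. Put $L'=\sum_jc_j$.

At each height $0,2,\dots,8n$, join $(0,0)$ to $(1,1)$ by the path $\mathsf X\mathsf Y$. Inserting these paths with both orientations decomposes $L_n-L'$ into $4n+2$ null-homologous cycles: one for each $c_j$, one at the top and one at the bottom. Up to vertical translation, they belong to a finite list independent of $n$. By Lemma \ref{lem:moves}, $\lambda(L_n)=\lambda(L')+O(n)$.

Write $L'=L_{\mathsf X}+L_{\mathsf Y}$ according to the direction of the circles. The cycle $L_{\mathsf X}$ bounds the sum of the $n$ annuli
\[
\{y=0,\ 2j\leq z\leq2j+4n\}\qquad(0\leq j<n).
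\]
Each annulus misses $L_{\mathsf X}+v$. It meets each of the $n$ translated circles of direction $\mathsf Y$ once, and misses those of direction $\mathsf Y^{-1}$. Hence $\lambda(L_{\mathsf X})=0$ and $\lk(L_{\mathsf X},L_{\mathsf Y}+v)=\pm n^2$. In the same way $\lambda(L_{\mathsf Y})=0$. Since $L_{\mathsf X}$ and $L_{\mathsf Y}$ are at distance at least $1$, both mixed terms of $\lambda(L')$ equal $\lk(L_{\mathsf X},L_{\mathsf Y})$. Therefore $|\lambda(L')|=2n^2$.
\end{proof}

Next we transplant this cycle to the quotient of $\R^3\smallsetminus\{0\}$ by a single similarity.

\begin{lemma}\label{lem:transplant}
For every $n\geq1$ there is a periodic necklace with $\nu=48n+40$ which has disjoint core polygons $K,K'$ with $|\lk(K,K')|=|\lambda(L_n)|$.
\end{lemma}

\begin{proof}
Fix $n$. Let $k$ be a large integer and put $\delta=\pi/k$. On the slab $\{|z|<k/2\}$ define
\[
\Phi(x,y,z)=e^{\delta y}(\cos\delta z\cos\delta x,\ \cos\delta z\sin\delta x,\ \sin\delta z).
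\]
This map identifies the quotient of the slab by $\Z(2k,0,0)$ with the complement of the third axis in $\R^3$. Under $\Phi$, horizontal translations correspond to similarities fixing $0$. The reflections in the planes $x=\mathrm{const}$ and $y=\mathrm{const}$ correspond to reflections in planes through the third axis and to inversions centered at $0$, respectively. We call their mirrors \emph{vertical}. As $k\to\infty$, the maps $\delta^{-1}(\Phi-\Phi(0))$ converge smoothly on compact sets to a Euclidean isometry.

Let $\mathcal L_k$ be the lattice generated by $a=(2,2/k,0)$ and $b=(0,2,0)$. Since $ka-b=(2k,0,0)$, we have
\[
\mathcal L_k=\Z a\oplus\Z(2k,0,0).
\]
Let $\gamma$ be the similarity corresponding to $a$. It has ratio $e^{2\pi/k^2}$ and rotation angle $2\pi/k$. With $D=\langle\gamma\rangle$, the map $\Phi$ embeds the quotient of the slab by $\mathcal L_k$ in $(\R^3\smallsetminus\{0\})/D$.

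In the paths defining $\ell_n$ and $\ell_0'$, shorten the last step $\mathsf Y^{-1}$ of \eqref{eq:word} to length $1-2/k$. Each path then has total displacement $a$, and repeating it gives a bi-infinite path invariant under $a$. The vertices and edges of these two paths will index the balls, so $\nu=2(24n+20)$. As $k\to\infty$, the union of the $\mathcal L_k$-translates of the two paths converges to the preimage of $L_n$ in $\R^3$. Below, ``the limit'' refers to this convergence, after translating by $\mathcal L_k$ into a fixed bounded region and rescaling the image under $\Phi$ by $\delta^{-1}$.

To a vertex $p$ we assign the ball $B(p)$ of radius $\frac25\delta|\Phi(p)|$ which is centered on the ray through $\Phi(p)$ and orthogonal to the sphere of radius $|\Phi(p)|$ about $0$. It is orthogonal to both vertical mirrors through $\Phi(p)$.

To an edge from $p$ to $q$ we assign the ball whose boundary is orthogonal to $\partial B(p)$, to $\partial B(q)$, and to two further spheres or planes. For a vertical edge these are the two vertical mirrors containing its image. For a horizontal edge they are the vertical mirror containing its image and the plane through $\Phi(p)$ normal to $\partial_z\Phi(p)$. In the limit, the four conditions determine exactly the sphere of radius $3/10$ about the midpoint of the edge. When spheres are represented by spacelike lines in $\R^{4,1}$, these conditions are linear, and they are independent in the limit. So for large $k$ the ball exists, is unique, and converges to the ball of Section \ref{sec:lattice}.

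The family of balls is $D$-invariant, and none of them contains $0$. Consecutive balls are orthogonal by construction. For large $k$, each ball lies in the image under $\Phi$ of the ball of radius $1/2$ about the corresponding vertex or midpoint. So two balls can meet only if these points have lifts within distance $1$ of each other. Modulo $\mathcal L_k$, the number of such pairs is bounded independently of $k$, and the nonconsecutive ones give disjoint balls in the limit. Hence (N1) holds for large $k$.

Every edge lies in a plane $x=\mathrm{const}$ or $y=\mathrm{const}$. So does the union of the two edges at any vertex, since no two horizontal steps are adjacent. Choose such a plane for each edge and vertex, periodically, and let $S_i$ be the reflection in the corresponding vertical mirror. By construction this mirror is orthogonal to the boundaries of $B_{i-1},B_i,B_{i+1}$. Consecutive mirrors are equal or orthogonal. Hence (N2) holds.

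Finally, the shear $(x,y,z)\mapsto(x,y+x/k,z)$ identifies $T$ with $\R^3/\mathcal L_k$. Composed with $\Phi$, it embeds any given compact part of $T$ in $(\R^3\smallsetminus\{0\})/D$ for large $k$. In these coordinates, the projections of the planes $E_i$ converge to the discs of Section \ref{sec:lattice}. We can therefore choose core polygons whose projections converge uniformly to those of the two polygons in \eqref{eq:lambda}. For large $k$ they are disjoint and have linking number $\pm\lambda(L_n)$.
\end{proof}

Apply Proposition \ref{prop:necklace} to the necklace of Lemma \ref{lem:transplant}. We obtain a convex cocompact surface group $\Gamma$ of genus $\nu/2+1=24n+21$. The error $200\nu$ in that proposition does not depend on $k$, so Lemma \ref{lem:quadraticlink} gives $|e(\Gamma)|=8n^2+O(n)$. Since $E(g)$ is nondecreasing and $8/24^2=1/72$, Theorem \ref{thm:quadratic} follows. \qed

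\subsection{Remarks on sharpness}

Theorem \ref{thm:main} determines the order of $E_\varepsilon(g)$. For $E(g)$ we have proved only a lower bound. For $\HH^2_\C$ we have proved only the upper bound of Theorem \ref{thm:upper}. Our examples use reflections in real hyperplanes, which do not exist in $\HH^2_\C$, and we do not know whether the exponent $3/2$ is optimal there.

\end{document}
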